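\documentclass[11pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
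\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\ddc}{dd^{c}}
\newcommand{\FS}{\om_{\mathrm{FS}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uhat}{\hat{u}}
\newcommand{\vv}{v\bar v}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1}\ \,}

\begin{document}

\title[Gromov compactness in higher dimensions]{Removal of singularities and Gromov compactness for pseudoholomorphic maps and symplectic vortices in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{32Q65, 53D20, 53C07, 32H04}

\begin{abstract}
We extend removal of singularities and Gromov compactness from Riemann surfaces to domains of any complex dimension. The target is a closed symplectic manifold with an arbitrary compatible almost complex structure. Singularities of pseudoholomorphic maps and symplectic vortices along analytic sets are removed by blowing up. Over a projective manifold, pseudoholomorphic maps of bounded energy subconverge to a pseudoholomorphic map defined on an algebraic cycle. The same holds for vortices if the structure group is a torus and, away from finitely many instanton points, for all compact connected groups over projective surfaces. In the remaining cases we prove convergence modulo bubbling. Everything rests on one a priori estimate: a pseudoholomorphic map is uniformly H\"older continuous with respect to a suitable Kodaira embedding of its domain.
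\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}\label{SecIntro}

Let $G$ be a compact connected Lie group and $(M,\om,\mu)$ a closed Hamiltonian $G$-manifold with an invariant $\om$-compatible almost complex structure $J$. Given a principal $G$-bundle $P$ over a connected K\"ahler manifold $(X,\om_X)$ of complex dimension $n$, the \emph{symplectic vortex equations}
\begin{equation}\label{EqVortex}
\delbar_{J,A}u=0,\qquad F_A^{0,2}=0,\qquad \Lambda F_A+\mu(u)=0
\end{equation}
couple a connection $A$ on $P$ to a section $u$ of $P(M):=P\times_GM$. They go back to Cieliebak, Gaio, and Salamon \cite{CGS} and Mundet i Riera \cite{MunHK}. When $G$ is trivial their solutions are the $J$-holomorphic maps $X\to M$. For $n=1$ the theory is built on two theorems, removal of singularities and compactness. They are due to Gromov \cite{Gro} for trivial $G$, to Mundet i Riera \cite{MunGW} for the circle, and to Ott \cite{Ott} for all $G$; see also \cite{CGMS} for aspherical targets and \cite{MT} for varying curves.

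For $n>1$ there are complete counterparts when $G$ is trivial and $J$ is \emph{integrable}. Siu \cite{Siu} and Ivashkovich \cite{Iva} proved that maps into compact K\"ahler manifolds extend meromorphically, Hironaka's theorem \cite{Hir} removes their indeterminacy, and by the work of Bishop \cite{Bis} and Fujiki \cite{Fuj} their graphs converge to analytic cycles. These arguments use holomorphic functions on $M$. For non-integrable $J$, the results we are aware of come from the theory of harmonic maps. Lin \cite{Lin} and Wang \cite{Wan} obtain partial regularity and smooth convergence off a rectifiable set, but no parametrization of what is lost there. The finer regularity results of Rivi\`ere and Tian \cite{RT} and Caniato \cite{Can} allow almost complex domains but need projective targets. Compactness for vortices in higher dimensions was studied for linear targets by Tian and Yang \cite{TY}.

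In this article we prove both theorems in higher dimensions without assuming that $J$ is integrable. They appear to be new already for trivial $G$. The equations are overdetermined for $n>1$, and we say nothing about existence of solutions; our results hold for every $J$.

\smallskip

We fix some notation. We identify $\gfr^*$ with $\gfr$ by an invariant inner product and write $\xi_M$ for the vector field generated by $\xi\in\gfr$, so that $\iota(\xi_M)\om=d\langle\mu,\xi\rangle$. The operator $\delbar_{J,A}u$ is the complex antilinear part of $d_Au:=du+A_M(u)$. The \emph{energy} of a vortex is
\[
E(A,u):=\frac12\int_X\bigl(|d_Au|^2+|F_A|^2+|\mu(u)|^2\bigr)\dvol .
\]
Vortices are smooth unless another class is specified. Throughout, $p>2n$ is fixed and $\al:=1-2n/p$. We write $\ddc:=i\del\delbar$, and $\FS$ is the curvature form of $\cO(1)$ on projective space.

\begin{definition}[Meromorphic vortices]\label{DefMero}
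A \emph{meromorphic vortex} consists of a connection $A$ of class $W^{1,p}_{\loc}$ on all of $X$ and a $C^1$-section $u$ over the complement of a closed analytic set of codimension at least two, solving \eqref{EqVortex} there, with the following property. For every open set $X'\Subset X$ there is a finite composition $\pi\colon Y\to X'$ of blow-ups with smooth centres such that $u\circ\pi$ extends to a $C^1$-section of $\pi^*P(M)$ over all of $Y$.
\end{definition}

\begin{theorem}[Removal of singularities]\label{ThmRemoval}
Let $S\subset X$ be a closed nowhere dense analytic set. Let $A$ be a connection of class $W^{1,p}_{\loc}$ on $X$ and $u$ a section of class $W^{1,p}_{\loc}$ on $X\setminus S$ such that \eqref{EqVortex} holds on $X\setminus S$. Assume one of the following.
\begin{enumerate}
\item $S$ has complex codimension at least two.
\item $d_Au$ is locally square integrable on $X$.
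\end{enumerate}
Then $(A,u)$ extends to a meromorphic vortex. The points to which $u$ does not extend continuously form an analytic set of codimension at least two. This set is empty if $M$ contains no nonconstant $J$-holomorphic sphere.
\end{theorem}

For trivial $G$, the extension of $u\circ\pi$ is a smooth $J$-holomorphic map. Thus the theorems of Siu and Hironaka hold for almost K\"ahler targets. For $n=1$ the statement is \cite[Thm.\,1.1]{Ott} for connections of class $W^{1,p}$.

\begin{remark}
Unlike in the integrable case, there is no extension across larger holes. Let $J$ be compatible on $\PP^2$, standard outside a small ball $B$, and not integrable. A meromorphic extension of the inclusion $\PP^2\setminus\overline B\to(\PP^2,J)$ would give a $J$-holomorphic map of positive degree from a complex surface onto $(\PP^2,J)$. By Sard's theorem $J$ would be integrable on a dense set, hence everywhere.
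\end{remark}

Our second result describes limits of vortices over any compact K\"ahler manifold, for any $G$.

\begin{theorem}[Convergence modulo bubbling]\label{ThmModulo}
Let $X$ be compact and let $(A_\nu,u_\nu)$ be vortices on $P$ with $\sup_\nu E(A_\nu,u_\nu)<\infty$. After passing to a subsequence, there exist a closed set $Z\subset X$ of finite $(2n-4)$-dimensional Hausdorff measure, a $G$-bundle $P_\infty\to X\setminus Z$, a meromorphic vortex $(A,u)$ on $P_\infty$, and a closed nowhere dense analytic set $S\subset X\setminus Z$ such that the following holds.
\begin{enumerate}
\item Near every compact set $K\subset X\setminus Z$ there are isomorphisms $\gamma_\nu\colon P_\infty\to P$ of class $W^{2,p}$ such that $\gamma_\nu^*A_\nu\to A$ weakly in $W^{1,p}$, and $\gamma_\nu^*u_\nu\to u$ in $C^1$ on compact subsets of $K\setminus S$.
\item $S$ has finitely many components of dimension $n-1$, their closures $D_j$ are hypersurfaces in $X$, and as measures on $X\setminus Z$
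\[
\tfrac12|d_{A_\nu}u_\nu|^2\dvol\ \longrightarrow\ \tfrac12|d_Au|^2\dvol+\sum_ja_j\dvol_{D_j}.
\]
Each $a_j>0$ is a sum of areas of $J$-holomorphic spheres in $M$.
\end{enumerate}
If $n=1$ or $G$ is a torus, then $Z$ is empty.
\end{theorem}

The set $Z$ is where instantons bubble off. The energy only detects the bubbling of $u$ along divisors, while a Gromov limit has to record the bubbles over subvarieties of every codimension. We now describe such limits when $X$ is projective; the form $\om_X$ is still arbitrary. The support of a cycle $Y$ is denoted by $|Y|$. Cycles converge in the sense of currents, which implies Hausdorff convergence of their supports.

\begin{definition}[Bubbled vortices]\label{DefBubbled}
Let $Z\subset X$ be closed and let $P_\infty$ be a $G$-bundle over $X\setminus Z$. A \emph{bubbled vortex} $(A,Y,\uhat)$ consists of
\begin{itemize}
\item a connection $A$ of class $W^{1,p}_{\loc}$ on $P_\infty$;
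\item an effective algebraic $n$-cycle $Y=\sum_{i\ge0}m_iY_i$ in $X\times\PP^N$, with projection $\pi\colon|Y|\to X$;
\item a continuous section $\uhat$ of $\pi^*P_\infty(M)$ over $|Y|\setminus\pi^{-1}(Z)$
\end{itemize}
subject to three conditions.
\begin{description}
\item[(Domain)] $m_0=1$, the map $Y_0\to X$ is birational, and $\dim\pi(Y_i)<n$ for $i\ge1$. Any two points in a fibre of $\pi$ are joined by a chain of rational curves in that fibre.
\item[(Holomorphicity)] On a resolution of each $Y_i$, the section $\uhat$ is of class $C^1$ and solves $\delbar_{J,\pi^*A}\uhat=0$.
\item[(Principal component)] $(A,\uhat\circ(\pi|_{Y_0})^{-1})$ is a meromorphic vortex on $X\setminus Z$.
\end{description}
\end{definition}

The \emph{bubbles} $Y_i$, $i\ge1$, are therefore uniruled, and $\uhat$ maps the rational curves in the fibres of $\pi$ to $J$-holomorphic spheres in the fibres of $P_\infty(M)$.

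\begin{definition}[Gromov convergence]\label{DefGromov}
A sequence of vortices $(A_\nu,u_\nu)$ \emph{Gromov converges} to $(A,Y,\uhat)$ if there exist an embedding $\iota\colon X\to\PP^N$, projective transformations $g_\nu\in\GL(N+1,\C)$, and isomorphisms $\gamma_\nu\colon P_\infty\to P$ of class $W^{2,p}$ near each compact set $K\subset X\setminus Z$ such that the following holds.
\begin{description}
\item[(Rescaling)] The graphs of $g_\nu\circ\iota$ converge to $Y$.
\item[(Connection)] $\gamma_\nu^*A_\nu\to A$ weakly in $W^{1,p}$.
\item[(Map)] If $x_\nu\in K$ and $(x_\nu,g_\nu\iota(x_\nu))\to y$, then $\gamma_\nu^*u_\nu(x_\nu)\to\uhat(y)$.
\item[(Homology)] If $Z=\emptyset$, then $(\gamma_\nu^*u_\nu)_*[X]=\sum_im_i\uhat_*[Y_i]$ in $H_{2n}(P_\infty(M);\mathbb Z)$ for large $\nu$.
\end{description}
\end{definition}

The $g_\nu$ take over the role of the M\"obius transformations in the one-dimensional theory. A single sequence of them exhibits all bubbles at once.

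\begin{theorem}[Gromov compactness for vortices]\label{ThmGromov}
Let $X$ be projective and let $(A_\nu,u_\nu)$ be vortices with $\sup_\nu E(A_\nu,u_\nu)<\infty$. Assume that $G$ is a torus, or that $n\le2$, or that the set $Z$ of Theorem~\ref{ThmModulo} is empty. Then a subsequence Gromov converges to a bubbled vortex, with $Z$ as in Theorem~\ref{ThmModulo}.
\end{theorem}

For maps we can also let the domain degenerate. Curves of bounded genus admit projective embeddings of bounded degree, so the hypotheses below are those of Gromov's theorem when $n=1$.

\begin{theorem}[Gromov compactness for maps]\label{ThmMaps}
Let $(M,\om)$ be a closed symplectic manifold with a compatible almost complex structure $J$. Let $X_\nu\subset\PP^m$ be connected smooth $n$-dimensional subvarieties of bounded degree, and $u_\nu\colon X_\nu\to M$ be $J$-holomorphic maps with
\[
\sup_\nu\int_{X_\nu}u_\nu^*\om\wedge\FS^{n-1}<\infty .
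\]
After passing to a subsequence, there exist embeddings $f_\nu\colon X_\nu\to\PP^N$, an effective algebraic $n$-cycle $Y=\sum_im_iY_i$ in $\PP^m\times\PP^N$ with connected support, and a continuous map $\uhat\colon|Y|\to M$ such that the following holds.
\begin{enumerate}
\item $\uhat$ is smooth and $J$-holomorphic on a resolution of each $Y_i$.
\item The graphs of $f_\nu$ converge to $Y$, and $u_\nu(x_\nu)\to\uhat(y)$ whenever $(x_\nu,f_\nu(x_\nu))\to y$.
\item $(u_\nu)_*[X_\nu]=\sum_im_i\uhat_*[Y_i]$ for large $\nu$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{CorFinite}
The $J$-holomorphic maps of energy at most $E$ from a projective manifold to $M$ lie in finitely many homotopy classes.
\end{corollary}

\begin{remark}
We do not prove Theorem~\ref{ThmGromov} when $n\ge3$ and instantons do bubble off; in that case we only have Theorem~\ref{ThmModulo}. What is missing is a substitute for Proposition~\ref{PropCover}. Our proofs also use that $J$ is compatible with $\om$, and not merely tamed by it.
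\end{remark}

The method does not extract bubbles one at a time. For maps from a fixed projective manifold, we find an embedding $\iota$ and a constant $C$, depending only on the energy bound, such that every $u$ satisfies
\begin{equation}\label{EqHolderIntro}
\dist\bigl(u(x),u(y)\bigr)\le C\dist\bigl(g\iota(x),g\iota(y)\bigr)^{1/(2n+1)}
\end{equation}
for some $g\in\GL(N+1,\C)$. Compactness then follows from that of the Chow variety and the Arzel\`a--Ascoli theorem. To prove \eqref{EqHolderIntro}, we use that $M$ has plurisubharmonic functions with logarithmic poles, even though it has no holomorphic functions. These were found by Chirka, see \cite{IR}. Their pull-backs serve as weights in H\"ormander's estimate. That logarithmic poles bound the Bergman distance from below is an idea of Diederich and Ohsawa \cite{DO} and B\l ocki \cite{Blo}. The overall strategy is inspired by the partial $C^0$-estimate of Donaldson and Sun \cite{DS} and by the projective framings of curves in \cite{AMS}. For vortices there is the further difficulty that the curvature is only known to be in $L^p$. We show that it is dominated by a closed positive form with bounded potential.

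Section~\ref{SecEstimate} contains the a priori estimate. Theorems~\ref{ThmRemoval} and~\ref{ThmModulo} are deduced from it in Sections~\ref{SecRemoval} and~\ref{SecModulo}. In Section~\ref{SecGromov} we globalize the estimate and prove Theorems~\ref{ThmGromov} and~\ref{ThmMaps} and Corollary~\ref{CorFinite}.

\section{A priori estimate}\label{SecEstimate}

In this section we bound the oscillation of a vortex on a ball by the Kodaira map of a weighted Bergman space. Let $B_r\subset\C^n$ be the open ball of radius $r$ about the origin, and let $\om_0:=\ddc|z|^2$. We fix a K\"ahler metric on $\overline B_4$, a closed nowhere dense analytic set $S\subset B_4$, and $0<\tau\le1$. A \emph{local vortex} is a pair $(A,u)$, where $A\in W^{1,p}(B_4)$ is a $\gfr$-valued $1$-form and $u\colon B_4\setminus S\to M$, that is smooth on $B_4\setminus S$ and solves
\begin{equation}\label{EqLocal}
\delbar_{J,A}u=0,\qquad F_A^{0,2}=0,\qquad\Lambda F_A+\tau\mu(u)=0,\qquad d^*A=0
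\end{equation}
there. A vortex in Coulomb gauge on a ball of radius $4r$ rescales to a local vortex with $\tau=r^2$. We put
\[
\eps:=\norm{A}_{W^{1,p}(B_4)}+\tau\bigl(1+\norm{d_Au}_{L^2(B_4)}^2\bigr).
\]
In this section, constants depend only on $n$, $p$, the target, an upper bound for $\eps$, and bounds on the K\"ahler metric, its inverse and its derivatives. In particular $\norm{A}_{C^\al}\le C\eps\le C$.

The pull-back of the coupling form (see \cite[Sec.\,5.1]{Ott}) is
\begin{equation}\label{EqCoupling}
T:=u^*\om-d\langle A,\mu(u)\rangle=T^+-\langle F_A,\mu(u)\rangle,\qquad T^+:=\om(d_Au\,\cdot\,,d_Au\,\cdot\,).
\end{equation}
By \eqref{EqLocal} and compatibility of $J$, the form $T^+$ is a semipositive $(1,1)$-form with trace $\frac12|d_Au|^2$. Hence $T$ is a gauge invariant closed $(1,1)$-form on $B_4\setminus S$. We call $(A,u)$ \emph{admissible} if $\eps<\infty$ and the integrable form $T$ is closed as a current on $B_4$. The latter is automatic if $S=\emptyset$.

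For a ball $B\subset B_1$ and a plurisubharmonic function $\Phi$ on $B_2$, let $\cH(B,\Phi)$ be the Hilbert space of holomorphic functions $f$ on $B$ with $\int_B|f|^2e^{-\Phi}<\infty$. If $x$ and $y$ are not common zeros of this space, we let $\sigma(x,y)$ be the sine of the angle between the complex lines spanned by the evaluation functionals at $x$ and $y$. Finally, put
\[
d_u(x,y):=|x-y|+\dist_M\bigl(u(x),u(y)\bigr).
\]

\begin{theorem}[A priori estimate, local version]\label{ThmLocal}
There are constants $k_0$ and $C$ such that for every admissible local vortex there exist functions $\varphi$ and $\psi$ on $B_2$ with
\[
\ddc\varphi=T,\qquad\norm{\varphi}_{L^p}\le C\bigl(1+\norm{d_Au}_{L^2}^2\bigr),\qquad\norm{\psi}_{W^{2,p}}\le C\eps
\]
and the following property. For $k\ge k_0$ the function $\Phi:=k(\varphi+2\psi+|z|^2)$ is plurisubharmonic. For every ball $B\subset B_1$ the space $\cH(B,\Phi)$ has no common zero in $B\setminus S$, and
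\[
d_u(x,y)^{2n+1}\le C\,\sigma(x,y)\qquad\text{for all }x,y\in B\setminus S .
\]
\end{theorem}

No smallness of the energy of $u$ is required. The theorem is proved at the end of this section, by combining Propositions~\ref{PropDominate}, \ref{PropPole} and~\ref{PropSeparate}.

\subsection{The Cauchy--Riemann equation}

For $v\in\C^n$ we write $\del_v:=\sum v_j\del/\del z_j$ and $f_{\vv}:=\del_v\del_{\bar v}f$. For a real $(1,1)$-form $\Om=i\sum\Om_{j\bar k}dz_j\wedge d\bar z_k$ we write $\Om(v):=\sum\Om_{j\bar k}v_j\bar v_k$. Let $a=\sum a_jd\bar z_j$ be the $(0,1)$-part of $A$, and set
\[
a(v):=\sum a_j\bar v_j,\qquad b(v):=\del_v\bigl(a(v)\bigr).
\]
Every point of $M$ is the centre of a chart in which $J=i$ at the origin, and we fix such charts with uniform size and bounds. In such a chart the first equation in \eqref{EqLocal} reads
\begin{equation}\label{EqFirst}
\del_{\bar v}u=q(u)\,\del_vu+\kappa(u)\,a(v).
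\end{equation}
Here $q:=-(1-Ji)^{-1}(1+Ji)$ is complex antilinear and vanishes at the origin, and $\kappa(\xi+i\eta):=-2(1-Ji)^{-1}(\xi_M+J\eta_M)$ is complex linear. We shrink the charts so that $|q|\le1/2$. Applying $\del_v$ to \eqref{EqFirst} gives
\[
(1-q)u_{\vv}=\kappa\,b(v)+O\bigl(|\del_vu|^2+|a(v)|^2\bigr),
\]
and therefore
\begin{equation}\label{EqSecond}
|u_{\vv}|\le C\bigl(|\del_vu|^2+|a(v)|^2+|b(v)|\bigr).
\end{equation}
Note also that $|\del_vu|^2\le C(T^+(v)+|v|^2)$.

We will use that analytic sets have capacity zero: on compact sets there are cut-off functions $0\le\chi_l\le1$ that vanish near $S$ and satisfy $\chi_l\to1$ almost everywhere and $\norm{d\chi_l}_{L^2}\to0$.

\begin{lemma}\label{LemRegular}
Let $A$ be any connection form of class $C^\al$ on a ball $B$, and let $S\subset B$ be a closed nowhere dense analytic set. Suppose that $u\colon B\to M$ is continuous, and is a $W^{1,2}_{\loc}$-solution of $\delbar_{J,A}u=0$ on $B\setminus S$. Then $u$ is a solution of class $C^{1,\al}_{\loc}$ on $B$, with bounds depending only on $\norm{A}_{C^\al}$ and the modulus of continuity of $u$.
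\end{lemma}

\begin{proof}
After shrinking $B$ we may assume that $u$ takes values in a chart and that $|q(u)|$ is as small as we wish. Write $\del_j:=\del/\del z_j$. For a cut-off function $\eta$, equation \eqref{EqFirst} gives
\begin{equation}\label{EqCutoff}
\del_{\bar j}(\eta u)=q(u)\,\del_j(\eta u)+O(|\eta|+|d\eta|).
\end{equation}
If $\eta$ is supported in $B\setminus S$, then $\del_{\bar j}(\eta u)$ and $\del_j(\eta u)$ have the same $L^2$-norm, so $\norm{\eta\,du}_{L^2}\le C\norm{\eta}_{W^{1,2}}$. Using the functions $\chi_l$ we find that $u\in W^{1,2}_{\loc}(B)$. Thus \eqref{EqCutoff} holds for all $\eta$. Now $\del_j(\eta u)$ is the Beurling transform of $\del_{\bar j}(\eta u)$ in the variable $z_j$. This transform is bounded on $L^2$ and $L^p$, so a Neumann series shows that $u\in W^{1,p}_{\loc}\subset C^\al_{\loc}$. Finally,
\[
\sum_j\del_j\bigl(\del_{\bar j}u-q(u)\del_ju\bigr)=\sum_j\del_j\bigl(\kappa(u)a_j\bigr)
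\]
is a strongly elliptic system in divergence form with coefficients and data in $C^\al$. Schauder's estimate completes the proof.
\end{proof}

\subsection{Domination of the curvature}

Let $(A,u)$ be an admissible local vortex, and abbreviate $E':=1+\norm{d_Au}_{L^2}^2$.

\begin{lemma}\label{LemPotential}
On $B_3$ we have $T=\ddc\varphi$ with $\norm{\varphi}_{L^p}\le CE'$.
\end{lemma}

\begin{proof}
By \eqref{EqCoupling} we have $T\ge-C|F_A|\om_0$ and $\norm{T}_{L^1}\le CE'$. Let $x\in B_{7/2}$ and $r<1/4$. The Lelong--Jensen formula, applied to mollifications of the closed current $T$, gives
\[
r^{2-2n}\int_{B_r(x)}T\wedge\om_0^{n-1}\le CE'+C\int_{B_4}|F_A|\,|z-x|^{2-2n}\le CE',
\]
since $p>n$. Hence $\int_{B_r(x)}|T|\le CE'r^{2n-2}$. Let $\varphi_0$ be the Newtonian potential of the Euclidean trace of $T|_{B_{7/2}}$, normalized so that $T-\ddc\varphi_0$ is trace-free on $B_{7/2}$. By \cite[Lemma 7.20]{GT}, or by Young's inequality if $n=1$, we have $\norm{\varphi_0}_{L^p}\le CE'$. A closed trace-free $(1,1)$-form has harmonic coefficients. So $T-\ddc\varphi_0$ is smooth with interior bounds $CE'$, and it has a smooth potential on $B_3$ bounded by $CE'$.
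\end{proof}

The next proposition estimates $b(v)$ by a form evaluated on the \emph{same} vector $v$. An estimate by the full energy density would be useless to us.

\begin{proposition}\label{PropDominate}
There is a function $\psi$ on $B_2$, smooth outside $S$, such that $\norm{\psi}_{W^{2,p}}\le C\eps$ and, on $B_2\setminus S$,
\[
|b(v)|\le\psi_{\vv}\quad\text{for all }v\in\C^n,\qquad\qquad T+\ddc\psi\ge T^+ .
\]
\end{proposition}

\begin{proof}
Let $\Delta:=\Lambda\ddc$ and fix a unit vector $v$. We write $O_{L^p}(\eps)$ and $O_{W^{-1,p}}(\eps)$ for terms bounded by $C\eps$ in these norms.

The equation $F_A^{0,2}=0$ says that $\delbar a=-\frac12[a\wedge a]$. By the K\"ahler identities, $\delbar{}^*a$ is a linear combination of $d^*A=0$ and of
\[
\Lambda dA=-\tau\mu(u)-\tfrac12\Lambda[A\wedge A].
\]
Since $W^{1,p}$ is an algebra and the Dolbeault Laplacian has scalar principal part, it follows that $\Delta a_j=c\tau\,\del_{\bar j}\mu(u)+O_{L^p}(\eps)$ for a universal constant $c$. We differentiate once more. The commutator $[\Delta,\del_v]$ has order two, so
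\begin{equation}\label{EqLaplaceB}
\Delta b(v)=c\tau\,\mu(u)_{\vv}+O_{W^{-1,p}}(\eps)
\end{equation}
as distributions on $B_3$. On $B_3\setminus S$, inequality \eqref{EqSecond} and formula \eqref{EqCoupling} give
\begin{equation}\label{EqMuBound}
|c\,\mu(u)_{\vv}|\le C_1T(v)+C(1+|\nabla A|)=C_1\varphi_{\vv}+C(1+|\nabla A|).
\end{equation}
The right-hand side is integrable and $\mu(u)\in W^{1,2}$. Integrating by parts against the functions $\chi_l$, we see that the distribution $\mu(u)_{\vv}$ agrees with the pointwise derivative. So \eqref{EqMuBound} holds for the distribution as well.

Solve $\Delta\psi_0=-\tau\varphi$ on $B_3$ with zero boundary values. By Lemma~\ref{LemPotential}, $\norm{\psi_0}_{W^{2,p}}\le C\eps$. The commutator $[\Delta,\del_v\del_{\bar v}]$ has order three, so
\[
\Delta(\psi_0)_{\vv}=-\tau\varphi_{\vv}+O_{W^{-1,p}}(\eps).
\]
Let $\lambda$ be a real linear functional of norm one on $\gfr\otimes\C$, and put $f:=\lambda(b(v))-C_1(\psi_0)_{\vv}$. By \eqref{EqLaplaceB} and \eqref{EqMuBound} the terms containing $\varphi_{\vv}$ cancel, and $\Delta f\ge e$ for some $e=O_{W^{-1,p}}(\eps)$. Solve $\Delta f'=e$ with $\norm{f'}_{C^0}\le C\norm{f'}_{W^{1,p}}\le C\eps$. Then $f-f'$ is subharmonic with $L^1$-norm at most $C\eps$. Hence $f\le C\eps$ on $B_2$. Taking the supremum over $\lambda$, we get
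\[
|b(v)|\le C_1(\psi_0)_{\vv}+C\eps .
\]
On the complex line spanned by $v$, the form $dA$ is a fixed multiple of the imaginary part of $b(v)$. So $|\langle F_A,\mu(u)\rangle(v)|\le C(|b(v)|+\eps)$. Thus $\psi:=C'(\psi_0+C''\eps|z|^2)$ has the required properties for suitable constants $C'$ and $C''$. It is smooth outside $S$ because $\varphi$ is.
\end{proof}

\subsection{Logarithmic poles}

The following lemma is a variant of Chirka's construction \cite{IR}. The function $\psi$ in it absorbs the unbounded derivatives of the connection.

\begin{lemma}\label{LemChirka}
Let $U$ be a complex manifold, let $w\colon U\to\C^l$ and $\psi\colon U\to\R$ be smooth, and put $r:=|w|$. Suppose that $\psi$ is plurisubharmonic and that for all tangent vectors $v$
\begin{align*}
|\del_{\bar v}w|&\le C_0r^\al|\del_vw|,&|w_{\vv}|&\le C_0\bigl(|\del_vw|^2+\psi_{\vv}\bigr),\\
|\del_v\psi|&\le C_0r^\al|\del_vw|,&|\psi|&\le C_0r^{1+\al}.
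\end{align*}
Then for every $r_0>0$ there is a smooth function $h$ on $\{r>0\}$ that vanishes on $\{r\ge r_0\}$ and satisfies
\[
\bigl|h-\log\min(r,1)^2\bigr|\le C,\qquad h_{\vv}\ge-C\bigl(|\del_vw|^2+\psi_{\vv}\bigr).
\]
The constant $C$ depends only on $C_0$, $r_0$, $l$ and $\al$.
\end{lemma}

\begin{proof}
Assume $0<r\le1$. If $\rho$ is a smooth real function on $\C^l\setminus\{0\}$, the chain rule gives
\begin{equation}\label{EqChain}
(\rho\circ w)_{\vv}=(\ddc\rho)(\del_vw)+O\bigl(|\nabla^2\rho|\,r^\al|\del_vw|^2\bigr)+O\bigl(|\nabla\rho|\,|w_{\vv}|\bigr).
\end{equation}
Let $\beta:=\al/2$. On $\C^l\setminus\{0\}$ the function $\log r^2$ is plurisubharmonic, and the Levi form of $r^\beta$ is at least $\frac14\beta^2r^{\beta-2}$. Hence
\[
(\log r^2+r^\beta)_{\vv}\ge\bigl(\tfrac14\beta^2r^{\beta-2}-Cr^{\al-2}\bigr)|\del_vw|^2-C_1r^{-1}\psi_{\vv}.
\]
The product rule and \eqref{EqChain} for $\rho=1/r$ give
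\[
(\psi/r)_{\vv}\ge(1-Cr^\al)\,r^{-1}\psi_{\vv}-Cr^{\al-2}|\del_vw|^2 .
\]
Since $\beta<\al$, the function $h':=\log r^2+r^\beta+2C_1\psi/r$ is plurisubharmonic on $\{0<r<r_1\}$ for a uniform $r_1\le\min(r_0,1)$. It differs from $\log r^2$ by a bounded amount. Put $h:=\eta(r)h'$, where $\eta=1$ on $[0,r_1/3]$ and $\eta=0$ on $[2r_1/3,\infty)$. Where $r_1/3\le r\le r_1$, the hypotheses bound $|h_{\vv}|$ by $C(|\del_vw|^2+\psi_{\vv})$.
\end{proof}

\begin{proposition}\label{PropPole}
Let $(A,u)$ be an admissible local vortex and $\psi$ as in Proposition~\ref{PropDominate}. For every $x\in B_1\setminus S$ there is a smooth function $h_x$ on $B_2\setminus(S\cup\{x\})$ that vanishes outside $B_{3/2}$ and satisfies
\[
\bigl|h_x-\log d_u(x,\cdot)^2\bigr|\le C,\qquad\ddc h_x\ge-C\,(T^++\ddc\psi+\om_0).
\]
\end{proposition}

\begin{proof}
Use the chart of $M$ centred at $u(x)$. On the open subset $U\subset B_2\setminus S$ that $u$ maps into this chart, define
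\[
w(z):=\Bigl(z-x,\ u(z)-\kappa(0)\sum_ja_j(x)(\bar z_j-\bar x_j)\Bigr).
\]
Then $r=|w|$ is uniformly comparable to $d_u(x,\cdot)$, and $|\del_vw|^2=|v|^2+|\del_vu|^2$. By \eqref{EqFirst} and the $C^\al$-bound on $A$,
\[
|\del_{\bar v}w|=\bigl|q(u)\del_vu+\kappa(u)a(v)(z)-\kappa(0)a(v)(x)\bigr|\le Cr^\al|\del_vw| .
\]
By \eqref{EqSecond} and Proposition~\ref{PropDominate}, $|w_{\vv}|\le C(|\del_vw|^2+\psi_{\vv})$. Subtract from $\psi$ its affine Taylor polynomial at $x$. Since $\psi$ is bounded in $C^{1,\al}$ and $|z-x|\le r$, the other two hypotheses of Lemma~\ref{LemChirka} then hold. Choose $r_0<1/4$ so small that $u$ stays in a fixed compact part of the chart on $\{r\le r_0\}$. The function given by the lemma extends by zero and has the stated properties.
\end{proof}

\subsection{Separation of points}

Let $U$ be a complex manifold of dimension $n$ and $L\to U$ a Hermitian holomorphic line bundle. For an $L$-valued $(n,0)$-form $s$, the expression $|s|^2$ is a volume form that involves no metric on $U$. Let $\cH$ be the space of holomorphic $s$ with $\norm{s}^2:=\int_U|s|^2<\infty$. Away from the base points of $\cH$ we define $\sigma(x,y)$ as before. It is the sine of the Fubini--Study distance between the images of $x$ and $y$ under the Kodaira map $U\to\PP(\cH^*)$.

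Given a positive $(1,1)$-form $\Om$ on $U$, an \emph{$\Om$-pole at $x$} is a smooth function $h\le0$ on $U\setminus\{x\}$ such that $\ddc h\ge-\Om$, and $h\le\log|z-x|^2+O(1)$ near $x$.

\begin{proposition}\label{PropSeparate}
Suppose that the complement of every finite subset of $U$ carries a complete K\"ahler metric, that the curvature form of $L$ is at least $(2n+2)\Om$, and that there is an $\Om$-pole at every point. Then $\cH$ has no base points. If $h_x$ and $h_y$ are $\Om$-poles at $x\ne y$ and $0<\de\le1$, then
\[
\max(h_x,h_y)\ge\log\de^2\ \text{ on }U\qquad\Longrightarrow\qquad\sigma(x,y)\ge c_n\de^{2n+1},
\]
where $c_n>0$ depends only on $n$.
\end{proposition}

\begin{proof}
We use H\"ormander's estimate in the form of \cite[Thm.\,4.1]{Dem}. On a manifold that carries a complete K\"ahler metric, consider a Hermitian line bundle with curvature form $\Theta>0$. Then every $\delbar$-closed $(n,1)$-form $f$ with values in this bundle can be written as $f=\delbar t$ with $\int|t|^2\le\int|f|_\Theta^2\dvol_\Theta$, provided the latter integral is finite. For $f=\delbar\chi\wedge s$ the integrand is $|\delbar\chi|_\Theta^2|s|^2$.

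First let $s$ be a holomorphic section near $y$ with $s(y)\ne0$, and let $\chi$ be a cut-off function with small support, equal to $1$ near $y$. Solve $\delbar t=\delbar\chi\wedge s$ on $U\setminus\{y\}$ with the additional weight $e^{-nh_y}$. The holomorphic section $\chi s-t$ is square integrable, so it extends over $y$. Since the weight is not integrable at $y$, we have $t(y)=0$. Hence $y$ is not a base point.

Now let $s_x,s_y\in\cH$ be unit vectors representing evaluation at $x$ and $y$, up to scale. Fix a smooth function $\chi_0\colon\R\to[0,1]$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$. Define
\[
\chi:=\chi_0(h_y-\log\de^2),\qquad\Psi:=nh_x+nh_y+\log(e^{h_y}+\de^2)\le\log2 .
\]
Then $\chi=1$ near $y$. Near $x$ we have $h_x<\log\de^2$, hence $h_y\ge\log\de^2$ and $\chi=0$. On the support of $d\chi$ we have $-2\le h_y-\log\de^2\le-1$. There $h_x\ge\log\de^2$, and so $e^{-\Psi}\le e^{2n}\de^{-4n-2}$. With $\lambda:=e^{h_y}/(e^{h_y}+\de^2)$,
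\[
\ddc\log(e^{h_y}+\de^2)=\lambda\,\ddc h_y+\lambda(1-\lambda)\,i\del h_y\wedge\delbar h_y .
\]
So the curvature form $\Theta$ of $L$ with the additional weight $e^{-\Psi}$ satisfies
\[
\Theta\ge\Om+\lambda(1-\lambda)\,i\del h_y\wedge\delbar h_y .
\]
On the support of $d\chi$ the factor $\lambda(1-\lambda)$ is bounded below by an absolute constant. Hence $|\delbar\chi|_\Theta$ is bounded by an absolute constant. We obtain a solution of $\delbar t=\delbar\chi\wedge s_y$ on $U\setminus\{x,y\}$ with
\[
\tfrac12\norm{t}^2\le\int|t|^2e^{-\Psi}\le C_n\de^{-4n-2}.
\]
As before, $s:=\chi s_y-t$ extends to an element of $\cH$, and $t$ vanishes at $x$ and $y$. Thus $s(x)=0$, $s(y)=s_y(y)$, and $\norm{s}\le C_n\de^{-2n-1}$. The first two relations say that $\langle s,s_x\rangle=0$ and $\langle s,s_y\rangle=1$. Therefore
\[
1\le\norm{s}\dist(s_y,\C s_x)=\norm{s}\,\sigma(x,y).\qedhere
\]
\end{proof}

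The completeness hypothesis holds for projective manifolds, and for the complement in a ball of a set that is analytic near the closed ball \cite[Thm.\,1.5]{Dem}.

\begin{proof}[Proof of Theorem~\ref{ThmLocal}]
Take $\varphi$ and $\psi$ from Lemma~\ref{LemPotential} and Proposition~\ref{PropDominate}. The current $\ddc\Phi$ has integrable coefficients and is at least $k(T^++\ddc\psi+\om_0)$. So $\Phi$ is plurisubharmonic, and in particular bounded above on $B_1$. Let $U:=B\setminus S$, and let $L$ be the trivial bundle with metric $e^{-\Phi}$. Square integrable holomorphic functions extend across $S$, so $\cH=\cH(B,\Phi)$. After subtracting a uniform constant, the functions $h_x$ of Proposition~\ref{PropPole} are $\Om$-poles for $\Om:=C(T^++\ddc\psi+\om_0)$. By the triangle inequality, $\max(h_x,h_y)\ge\log d_u(x,y)^2-C$. For $k\ge k_0:=(2n+2)C$ the theorem now follows from Proposition~\ref{PropSeparate}.
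\end{proof}

\section{Removal of singularities}\label{SecRemoval}

We prove Theorem~\ref{ThmRemoval} in two stages. We first check that the a priori estimate applies. Then we resolve the indeterminacy of the Kodaira map, which is a problem in complex analysis.

By Uhlenbeck's theorem \cite{Uhl}, \cite[Thm.\,B]{Weh}, near each point of $X$ there is a trivialization of class $W^{2,p}$ in which $d^*A=0$. In this gauge $(A,u)$ is smooth outside $S$, by Lemma~\ref{LemRegular} and elliptic bootstrapping. After rescaling, it is a local vortex.

\subsection{Extension of the coupling form}

\begin{lemma}\label{LemClosed}
Let $(A,u)$ be a local vortex. If $S$ has codimension at least two, then $d_Au\in L^2_{\loc}(B_4)$. If $d_Au\in L^2_{\loc}(B_4)$, then $T$ is a closed current on $B_4$.
\end{lemma}

\begin{proof}
Suppose first that $S$ has codimension at least two. By general position $H^2(B_4\setminus S;\R)=0$, so $T=d\beta$ for a smooth form $\beta$ on $B_4\setminus S$. Choose affine coordinates centred at a given point of $S$ such that no coordinate axis lies in $S$. Consider small discs $D$ parallel and close to one axis, with boundaries in a fixed compact subset of $B_4\setminus S$. Almost all of them miss $S$, and for these
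\[
\int_DT^+=\int_{\del D}\beta+\int_D\langle F_A,\mu(u)\rangle\le C+C\int_D|F_A| .
\]
Integrating over the discs and summing over the axes proves the first claim.

The second claim is trivial for $n=1$. For $n\ge2$ we adapt an argument of Skoda \cite{Sko}. The current $dT$ is locally flat and has dimension $2n-3$. By Federer's support theorem \cite[4.1.20]{Fed} it vanishes if it is supported in an analytic set of codimension two. So it suffices to consider a point near which $S=\{z_1=0\}$. Write $z=(z_1,z')$, let $\om'$ be the Euclidean form in $z'$, and let $\eta(z')$ be a cut-off function. For small $z_1\ne0$ put
\[
m(z_1):=\int_{\{z_1\}\times\C^{n-1}}\eta^2\,T\wedge\om'^{\,n-2}.
\]
The form $\ddc m$ is the fibre integral of $T\wedge\ddc(\eta^2)\wedge\om'^{\,n-2}$, so it is integrable on the punctured disc. Hence the mean of $m$ over the circle $|z_1|=r$ is $O(\log1/r)$. Let $d'u$ be the derivative of $u$ in the directions of $z'$. We use the first expression for $T$ in \eqref{EqCoupling} and integrate by parts on the slice. Since $A$ is bounded, this gives
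\begin{equation}\label{EqSlice}
\int_{\{z_1\}\times\C^{n-1}}\eta^2|d'u|^2\le C\bigl(m(z_1)+1\bigr).
\end{equation}
The integral of $1/(r\log(1/r))$ diverges at $0$. So for every $\de>0$ there is a cut-off function $\chi(|z_1|)$ that vanishes near $0$, equals $1$ for $|z_1|\ge\de$, and satisfies $\int|d\chi|^2\log(1/|z_1|)\le1$. The $dz_1\wedge d\bar z_1$-component of $T$ does not contribute to $d\chi\wedge T$. Hence
\[
|d\chi\wedge T|\le C|d\chi|\,(1+|d'u|)(1+|du|+|F_A|).
\]
Let $\gamma$ be a test form supported where $\eta=1$. By \eqref{EqSlice} and the Cauchy--Schwarz inequality,
\[
\Bigl|\int\chi\,T\wedge d\gamma\Bigr|=\Bigl|\int d\chi\wedge T\wedge\gamma\Bigr|\le C\Bigl(\int_{\{|z_1|\le\de\}\cap\operatorname{supp}\gamma}1+|du|^2+|F_A|^2\Bigr)^{1/2}.
\]
Letting $\de\to0$ we get $dT=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmRemoval}}

For a plurisubharmonic function $\Phi$, the multiplier ideal $\cI(\Phi)$ is the sheaf of holomorphic germs $f$ such that $|f|^2e^{-\Phi}$ is integrable. By Nadel's theorem it is coherent, and on a ball $B$ it is generated at every point by $\cH(B,\Phi)$; see \cite{Nad} and the proof of \cite[Prop.\,5.7]{DemBook}.

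Let $X'\Subset X$. By Lemma~\ref{LemClosed} we can cover the closure of $X'$ by finitely many balls $B_1$ such that $(A,u)$ is an admissible local vortex on each $B_4$. Apply Theorem~\ref{ThmLocal} on each of them with the same $k$. The functions $\psi$ are bounded, and the functions $\varphi$ are local potentials of the same current $T$. Hence the ideals $\cI(\Phi)$ glue to a coherent ideal $\cI$, whose zero set lies in $S$. By Hironaka's theorem there is a finite composition $\pi\colon Y\to X'$ of blow-ups, with smooth centres lying over this zero set, such that $\cI\cdot\cO_Y$ is locally principal.

Let $y_0\in Y$ lie over one of the balls, and let $\cH:=\cH(B_1,\Phi)$. There are $f_0\in\cH$ and a neighbourhood $V$ of $y_0$ such that $f_0\circ\pi$ generates $\cI\cdot\cO_Y$ on $V$. The linear map
\[
\cH\to\cO(V),\qquad f\mapsto(f\circ\pi)/(f_0\circ\pi),
\]
is continuous by the closed graph theorem. Composing it with evaluation at $y\in V$ gives a functional $e_y\in\cH^*$ with $e_y(f_0)=1$. By Cauchy's estimates, $y\mapsto e_y$ is locally Lipschitz in norm. For $y\notin\pi^{-1}(S)$ the functional $e_y$ is a multiple of evaluation at $\pi(y)$. Theorem~\ref{ThmLocal} therefore shows that $u\circ\pi$ is uniformly continuous near $y_0$ on the complement of $\pi^{-1}(S)$. So $u\circ\pi$ extends continuously to $Y$. Since $\pi^*A$ is of class $C^\al$, the extension is of class $C^1$ by Lemma~\ref{LemRegular}.

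It follows that $u$ extends continuously to every point over which $\pi$ is an isomorphism. This covers all points outside the zero set of $\cI$, and also all points outside an analytic set of codimension two. Conversely, suppose $u$ extends continuously to a point $x$. Then $u(x')$ stays in a small ball in $M$ for $x'$ near $x$, and so does the extension of $u\circ\pi$ near $\pi^{-1}(x)$. The proof of Lemma~\ref{LemRegular} only uses small oscillation, so $u$ is of class $C^1$ near $x$. Then $(A,u)$ is smooth near $x$ in Coulomb gauge, $\varphi$ is smooth, and $\cI$ is trivial at $x$. So the points of discontinuity in $X'$ are exactly the zeros of $\cI$, and they form an analytic set of codimension at least two.

Finally, any two points in a fibre of a composition of blow-ups with smooth centres are joined by a chain of rational curves in that fibre. On such a curve $\pi^*A$ vanishes, so $u\circ\pi$ restricts to a $J$-holomorphic sphere in $M$. If all these spheres are constant, then $u\circ\pi$ descends to a continuous section over $X'$. This proves Theorem~\ref{ThmRemoval}.\qed

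\section{Convergence modulo bubbling}\label{SecModulo}

This section is devoted to Theorem~\ref{ThmModulo}. Let $(A_\nu,u_\nu)$ be vortices of bounded energy over a compact K\"ahler manifold $X$, with coupling forms $T_\nu$. We pass to subsequences without changing the notation.

\subsection{The limit connection}\label{SubLimitConnection}

Embed $G$ in a unitary group. The connections $A_\nu$ are integrable, $F_{A_\nu}$ is bounded in $L^2$, and $\Lambda F_{A_\nu}$ is bounded in $L^\infty$ because $M$ is compact. For such a sequence, Uhlenbeck's theorem \cite[Thm.\,5.2]{UY} (for surfaces see also \cite[Prop.\,2.9]{DW}) provides a closed set $Z$ of finite $(2n-4)$-dimensional measure such that, for a subsequence,
\begin{equation}\label{EqLp}
\sup_\nu\norm{F_{A_\nu}}_{L^p(K)}<\infty\qquad\text{for every compact }K\subset X\setminus Z .
\end{equation}
If $n=1$ the curvature is bounded and we take $Z=\emptyset$. If $G$ is a torus, then $F_{A_\nu}$ is a closed $(1,1)$-form with bounded trace. By the K\"ahler identities $d^*F_{A_\nu}$ is then bounded in $W^{-1,p}$, so $F_{A_\nu}$ is bounded in $L^p(X)$. Again we take $Z=\emptyset$.

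Exhaust $X\setminus Z$ by compact submanifolds with boundary, and apply weak compactness \cite[Thm.\,A]{Weh} on each. The limits on two successive pieces are gauge equivalent on the smaller one. They glue to a connection $A$ of class $W^{1,p}_{\loc}$ on a bundle $P_\infty\to X\setminus Z$, and we obtain isomorphisms $\gamma_\nu$ with $\gamma_\nu^*A_\nu\to A$ weakly in $W^{1,p}$.

By \eqref{EqLp} and \cite[Thm.\,B]{Weh}, every point of $X\setminus Z$ has a neighbourhood on which, after rescaling and in suitable gauges, the $(A_\nu,u_\nu)$ are local vortices with empty singular set and bounded $\eps$. These gauges differ from $\gamma_\nu$ by transformations that are bounded in $W^{2,p}$ and so subconverge in $C^1$. It therefore suffices to prove convergence of $u_\nu$ in the local gauges.

\subsection{The singular set}

The forms $T_\nu$ are bounded in $L^1$, so we may assume that they converge to a closed current $T_\infty$. Let $S$ be the set of points of $X\setminus Z$ near which $T_\infty$ has no bounded potential.

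\begin{lemma}\label{LemSingular}
The set $S$ is analytic and nowhere dense. In the local gauges, a subsequence of $(A_\nu,u_\nu)$ converges smoothly outside $S$.
\end{lemma}

\begin{proof}
On one of the balls, let $\Phi_\nu$ be the functions of Theorem~\ref{ThmLocal} with $k=k_0$. They are plurisubharmonic and bounded in $L^p$. So they are uniformly bounded above on $B_1$ and subconverge in $L^1_{\loc}$ to a plurisubharmonic function $\Phi$. Up to a bounded function, $\Phi/k$ is a potential of $T_\infty$. Hence the zero set of $\cI(2\Phi)$ is contained in $S$.

Let $x\in B_1$ be a point outside this zero set, so that $e^{-2\Phi}$ is integrable near $x$. By the semicontinuity theorem of Demailly and Koll\'ar \cite[Thm.\,0.2]{DK}, $e^{-\Phi_\nu}\to e^{-\Phi}$ in $L^1(B)$ for a small ball $B$ about $x$. Thus the constant function $1$ has bounded norm in $\cH(B,\Phi_\nu)$, and the evaluation functionals have norms bounded below. Since $\Phi_\nu$ is bounded above, Cauchy's estimates show that these functionals are uniformly Lipschitz on a smaller ball. There we get $\sigma(y,y')\le C|y-y'|$. By Theorem~\ref{ThmLocal} the maps $u_\nu$ are equicontinuous near $x$. Lemma~\ref{LemRegular} and elliptic bootstrapping in \eqref{EqLocal} now bound all derivatives of $(A_\nu,u_\nu)$ near $x$. In particular $T_\infty$ is smooth near $x$, and $x\notin S$. So $S\cap B_1$ is the zero set of the nonzero coherent ideal $\cI(2\Phi)$.
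\end{proof}

The limit $(A,u)$ solves \eqref{EqVortex} on $X\setminus(Z\cup S)$, and $d_Au\in L^2$ by Fatou's lemma. By Theorem~\ref{ThmRemoval} it extends to a meromorphic vortex on $X\setminus Z$. This proves part (i) of Theorem~\ref{ThmModulo}.

\subsection{The energy identity}

Let $T$ be the coupling form of $(A,u)$. It is closed on $X\setminus Z$ by Lemma~\ref{LemClosed}. The forms $\langle F_{A_\nu},\mu(u_\nu)\rangle$ converge weakly in $L^p_{\loc}$ to $\langle F_A,\mu(u)\rangle$. Hence
\[
T_\infty-T=\lim_\nu T_\nu^+-T^+
\]
is a closed positive $(1,1)$-current supported in $S$. By the support theorem it equals $\sum_ja_j[D_j]$, where the $D_j$ are the $(n-1)$-dimensional components of $S$ and $a_j\ge0$. Taking traces gives the formula in (ii).

Near a general point of $D_j$ the vortex $(A,u)$ is smooth in the local gauge, and $S=\{z_1=0\}$ in suitable coordinates $(z_1,z')$. We have $a_j>0$, since otherwise $T_\infty$ would be smooth there. Let $\chi(z_1)$ be a cut-off function equal to $1$ near $0$, and put
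\[
m_\nu(z'):=\int_{\C\times\{z'\}}\chi T_\nu,\qquad m(z'):=\int_{\C\times\{z'\}}\chi T .
\]
Then $m_\nu\to m+a_j$ as distributions. Since $T_\nu$ is closed, $dm_\nu$ only involves $T_\nu$ on the support of $d\chi$, where the convergence is smooth. Hence $m_\nu(0)\to m(0)+a_j$. Integrating the exact term in \eqref{EqCoupling} by parts, we obtain
\begin{equation}\label{EqDefect}
\int_{\C\times\{0\}}\chi\,u_\nu^*\om\ \longrightarrow\ \int_{\C\times\{0\}}\chi\,u^*\om+a_j .
\end{equation}
In particular the $u_\nu$ have bounded energy on a disc $D\subset\C\times\{0\}$ about the origin. Their graphs are holomorphic for the almost complex structures on $D\times M$ determined by $A_\nu$ as in \cite[Sec.\,3.1]{Ott}, and these structures converge uniformly. By Gromov compactness for continuous almost complex structures \cite[Thm.\,1.1]{IS}, suitable parametrizations of the graphs subconverge uniformly to a stable curve. It consists of the graph of $u$ and of $J$-holomorphic spheres in $\{0\}\times M$. By \eqref{EqDefect} the total area of these spheres is $a_j$.

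Thus the $a_j$ are bounded below by the minimal area of a nonconstant $J$-holomorphic sphere. The set $Z$ has vanishing $(2n-3)$-dimensional measure, so by Shiffman's theorem \cite{Shi} the closure of $D_j$ is a hypersurface in $X$. Volumes of hypersurfaces in $X$ are bounded below, and $\sum_ja_j\operatorname{Vol}(D_j)$ is finite. Hence there are finitely many $D_j$. This completes the proof of Theorem~\ref{ThmModulo}.\qed

\section{Gromov compactness}\label{SecGromov}

We now replace the local Bergman spaces by a single finite-dimensional one. In Section~\ref{SubCover} we cover $X$ by balls on which the errors $\eps$ are summable. In Section~\ref{SubGlobal} we use these covers to prove a global version of the a priori estimate. Section~\ref{SubLimits} treats limits of maps on varying algebraic domains, and the proofs of the main results are assembled in Section~\ref{SubProof}.

In Sections~\ref{SubCover} and~\ref{SubGlobal} we assume that $X\subset\PP^m$, that $(A_\nu,u_\nu)$ and $Z$ are as in Section~\ref{SecModulo}, and that $Z=\emptyset$ or $n=2$. Constants are independent of $\nu$, which we often drop from the notation.

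\subsection{Covers with summable errors}\label{SubCover}

Fix holomorphic charts centred at the points of $X$, with uniform size and bounds, that distort distances by a factor of at most two. Given points $x_i$ and small radii $r_i$, we rescale the chart at $x_i$ by $r_i$ and denote by $B^i_t\subset X$ the image of $B_t$.

\begin{proposition}\label{PropCover}
For every $\nu$ there are finitely many $x_i$ and $r_i$ such that the following holds.
\begin{enumerate}
\item The balls $B_1^i$ cover $X$.
\item In a suitable gauge on $B_4^i$, the pair $(A_\nu,u_\nu)$ is a local vortex with $\tau=r_i^2$ and $S=\emptyset$. The corresponding numbers $\eps_i$ satisfy $\sum_i\eps_i\le C$.
\item For every compact set $K\subset X\setminus Z$, the radii of the balls $B_1^i$ meeting $K$ are bounded below independently of $\nu$.
\end{enumerate}
\end{proposition}

If $Z=\emptyset$, a fixed cover will do, by Section~\ref{SubLimitConnection}. For $n=2$ we need the decay of curvature along necks, which we derive by the usual Chern--Simons argument (compare \cite[Ch.\,7]{DonKro}). Fix a small $R>0$.

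\begin{lemma}\label{LemNeck}
Let $n=2$. For $y\in X$ and $l\ge0$ let $N_l(y)$ be the annulus $\{2^{1-l}R\le\dist(\cdot,y)\le2^{2-l}R\}$. Then $\sum_l\norm{F_A}_{L^2(N_l(y))}\le C$.
\end{lemma}

\begin{proof}
We use the trace norm of the unitary group containing $G$. Put $e_l:=\int_{N_l(y)}|F_A|^2+16^{-l}$. In each annulus choose a geodesic sphere $\Sigma_l$ about $y$ such that, after rescaling it to unit radius, $\norm{F_A}_{L^2(\Sigma_l)}^2\le Ce_l$. The three-sphere is simply connected. So by weak compactness and the local slice theorem \cite[Thms.\,A and F]{Weh}, if $e_l$ is small there is a gauge on $\Sigma_l$ in which $\norm{A}_{W^{1,2}}^2\le Ce_l$. In this gauge the Chern--Simons integral over $\Sigma_l$ is at most $Ce_l$ in absolute value.

Suppose that $s<t$ and $e_s+\dots+e_t\le\eps_*$, where $\eps_*$ is small. The integral of $\tr(F_A\wedge F_A)$ over the region between $\Sigma_s$ and $\Sigma_t$ is congruent modulo $8\pi^2\mathbb Z$ to the difference of the two Chern--Simons integrals. Both numbers are small, so they are equal. The self-dual part $F_A^+=\frac12(\Lambda F_A)\om_X$ is bounded, and the region has volume at most $C16^{-s}\le Ce_s$. Since $|F_A|^2\dvol=2|F_A^+|^2\dvol+\tr(F_A\wedge F_A)$, we obtain
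\begin{equation}\label{EqHole}
\sum_{s<l<t}e_l\le C(e_s+e_t).
\end{equation}
For such $s$ and $t$, put $\varsigma_k:=\sum_{s+k\le l\le t-k}e_l$. Applying \eqref{EqHole} to the subintervals gives $\varsigma_{k+1}\le C(\varsigma_k-\varsigma_{k+1})$. So $\varsigma_k$ decays geometrically at a uniform rate, and $\sum_{s\le l\le t}\sqrt{e_l}\le C$. Since $\sum_le_l$ is bounded, the indices split into a bounded number of intervals, each of which is a single index or has sum at most $\eps_*$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropCover} for $n=2$]
Write $B(x,r)$ for geodesic balls, fix a small $\eps_0>0$, and let
\[
r(x):=\sup\Bigl\{r\le R:\int_{B(x,r)}|F_A|^2\le\eps_0\Bigr\}.
\]
This function is positive and $1$-Lipschitz. Choose a maximal disjoint family of balls $B(x_i,r(x_i)/200)$, and put $r_i:=r(x_i)/40$. Then (i) holds. The balls $B_i^*:=B(x_i,r(x_i)/4)$ contain $B_5^i$ and have bounded overlap. By \eqref{EqLp}, $r(x)$ is uniformly bounded below on compact subsets of $X\setminus Z$, which gives (iii).

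Put $A$ in Uhlenbeck's Coulomb gauge on the rescaled ball $B_5$. Then $\norm{A}_{W^{1,2}}\le C\norm{F_A}_{L^2}$ is small, and $A$ solves the elliptic system $d^*A=0$, $d^+A+\frac12[A\wedge A]^+=F_A^+$ with $|F_A^+|\le Cr_i^2$. The interior estimate for this system, together with the scaling of the energy of $u$ in complex dimension two, gives
\[
\eps_i\le C\Bigl(\norm{F_A}_{L^2(B_i^*)}+r_i^2+\int_{B_i^*}|d_Au|^2\Bigr).
\]
The last terms have bounded sum, because of the bounded overlap.

To sum the other two, choose points $y_1,y_2,\dots$ inductively. Let $y_j$ minimize $r$ among the points $x$ with $\dist(x,y_k)\ge r(x)+r(y_k)$ for all $k<j$. The balls $B(y_j,r(y_j))$ are disjoint, and each has radius $R$ or carries energy $\eps_0$. So the process stops after a bounded number of steps. For every $i$ there is then an index $j=j(i)$ with
\[
r(y_j)\le r(x_i),\qquad\dist(x_i,y_j)\le2r(x_i).
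\]
By disjointness, the number of $i$ with given $j(i)$ and with $r(x_i)$ in a given dyadic interval is bounded. Hence $\sum_ir_i^2\le C$. If $\dist(x_i,y_j)\le r(x_i)/2$, then $r(y_j)\le r(x_i)\le2r(y_j)$, so there are only boundedly many such $i$. For every other $i$, the ball $B_i^*$ is covered by at most five annuli $N_l(y_j)$ with radii comparable to $r(x_i)$. Each annulus occurs for boundedly many $i$. By Lemma~\ref{LemNeck}, $\sum_i\norm{F_A}_{L^2(B_i^*)}\le C$. This proves (ii).
\end{proof}

\subsection{The global estimate}\label{SubGlobal}

The coupling form need not represent a rational class. The next lemma allows us to use a fixed line bundle nevertheless.

\begin{lemma}\label{LemBundle}
Let $V\subset\PP^m$ be a connected smooth subvariety of dimension $n$, and let $\Om$ be a K\"ahler form on $V$. If $d$ is an integer with $(2\pi)^nd>\int_V\Om\wedge\FS^{n-1}$, then $\cO_V(d)$ has a Hermitian metric with curvature form at least $\Om$.
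\end{lemma}

\begin{proof}
Let $\varpi\colon V\to\PP^n$ be a finite linear projection. The current $\varpi_*\Om$ is cohomologous to $\lambda\FS$, where $\lambda:=(2\pi)^{-n}\int_V\Om\wedge\FS^{n-1}<d$. Its local potentials are obtained by summing local potentials of $\Om$ over the fibres, so they are continuous. Thus $\varpi^*\varpi_*\Om-\Om$ has continuous potentials. Over the complement of the branch locus they are sums of plurisubharmonic functions coming from the other sheets. So they are plurisubharmonic everywhere. Adding $(d-\lambda)\FS$, we obtain a strictly positive closed current with continuous potentials in the class $d[\FS]-[\Om]$. By Richberg's theorem \cite{Ric} this class contains a K\"ahler form $\Om'$. By the $\del\delbar$-lemma, $\Om+\Om'$ is the curvature form of a metric on $\cO_V(d)$.
\end{proof}

\begin{theorem}[A priori estimate, global version]\label{ThmGlobal}
There exist an embedding $\iota\colon X\to\PP^N$ and $g_\nu\in\GL(N+1,\C)$ with the following property. For every compact set $K\subset X\setminus Z$ there is a constant $C_K$ such that for all $\nu$ and all $x,y\in K$
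\[
\dist\bigl(\gamma_\nu^*u_\nu(x),\gamma_\nu^*u_\nu(y)\bigr)^{2n+1}\le C_K\dist\bigl(g_\nu\iota(x),g_\nu\iota(y)\bigr).
\]
Here the left-hand side refers to a fixed metric on $P_\infty(M)$.
\end{theorem}

\begin{proof}
Take the cover of Proposition~\ref{PropCover}. Let $\psi_i$ be the function of Proposition~\ref{PropDominate} on $B_2^i$, and let $0\le\rho_i\le1$ be the rescaling of a fixed cut-off function supported in $B_2$ and equal to $1$ on $B_{3/2}$. In unitary homogeneous coordinates $\zeta=(\zeta_0,\zeta')$ with $x_i=[1:0]$, define
\[
\ell_i:=\log\frac{r_i^2|\zeta_0|^2+|\zeta'|^2}{|\zeta|^2},\qquad\theta_i:=\FS+\ddc\ell_i .
\]
Then $\log r_i^2\le\ell_i\le0$. The form $\theta_i$ is K\"ahler, and on $B_2^i$ it is at least a uniform multiple of $r_i^{-2}\FS$, hence of the Euclidean form of the rescaled chart. Since $\norm{\psi_i}_{C^1}\le C\eps_i$, we have $\ddc(\rho_i\psi_i)\ge\rho_i\ddc\psi_i-C_1\eps_i\theta_i$. Define the closed form
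\[
\Om_0:=T+2\ddc\sum_i\rho_i\psi_i+2C_1\sum_i\eps_i\theta_i+\FS .
\]
At every point some $\rho_i$ equals $1$, and all $\psi_i$ are plurisubharmonic. So Proposition~\ref{PropDominate} gives
\[
\Om_0\ge T^++\sum_i\rho_i\ddc\psi_i+\FS>0 .
\]
Moreover, $\int_X\Om_0\wedge\FS^{n-1}\le C$, by the energy bound and Proposition~\ref{PropCover}\,(ii).

For $x\in B_1^i$, extend the function $h_x$ of Proposition~\ref{PropPole} by zero to $X\setminus\{x\}$. It satisfies $\ddc h_x\ge-C_2(T^++\rho_i\ddc\psi_i+\theta_i)$. Hence, for a uniform constant $C_3$,
\[
\tilde h_x:=h_x+C_2\ell_i-C_3
\]
is an $\Om$-pole at $x$, where $\Om:=C_2\Om_0$. By Lemma~\ref{LemBundle} there is an integer $d\ge n+2$, independent of $\nu$, such that $L:=\cO_X(d)$ has a metric with curvature at least $(2n+2)\Om$. The bundle $K_X\otimes L$ is very ample. Let $\iota$ be the embedding given by a fixed basis of $\cH:=H^0(X,K_X\otimes L)$. The metric on $L$ depends on $\nu$ and determines an inner product on $\cH$. An orthonormal basis gives an embedding of the form $g_\nu\circ\iota$, and $\sigma(x,y)$ is the sine of the distance between $g_\nu\iota(x)$ and $g_\nu\iota(y)$.

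Now let $x\in K$. By Proposition~\ref{PropCover}\,(iii) the radius $r_i$ is bounded below, so $\ell_i$ is bounded. On a ball of fixed radius about $x$, both the gauge on $B_4^i$ and the gauge $\gamma_\nu$ have bounded connection forms. Hence they differ by a uniformly Lipschitz gauge transformation. Write $d_\nu$ for the distance on the left-hand side of the theorem. It follows that $\tilde h_x\ge\log d_\nu(x,\cdot)^2-C_K$ on this ball, and $\tilde h_x\ge-C_K$ outside it. For $x,y\in K$ the triangle inequality then gives
\[
\max(\tilde h_x,\tilde h_y)\ge\log d_\nu(x,y)^2-C_K\qquad\text{on }X .
\]
The theorem follows from Proposition~\ref{PropSeparate}.
\end{proof}

\subsection{Limits on algebraic domains}\label{SubLimits}

We use two standard facts. Effective cycles of bounded degree in a projective manifold form a compact space. Smooth subvarieties of bounded degree form finitely many connected families, so their numerical invariants are bounded.

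\begin{lemma}\label{LemLimit}
Let $\Gamma_\nu$ be connected smooth $n$-dimensional subvarieties of a projective manifold $Q$ that converge to a cycle $Y=\sum_im_iY_i$. Let $O\subset Q$ be open, and let $A_\nu$ be connection forms on $O$ that are bounded in $C^\al$ and converge uniformly to $A$. Let $w_\nu\colon\Gamma_\nu\cap O\to M$ be solutions of $\delbar_{J,A_\nu}w_\nu=0$ that are uniformly H\"older continuous for the distance of $Q$. Then a subsequence converges to a continuous map $\uhat\colon|Y|\cap O\to M$, in the sense that $w_\nu(y_\nu)\to\uhat(y)$ whenever $y_\nu\to y\in O$. On a resolution of each $Y_i$, the map $\uhat$ is a $C^1$-solution of $\delbar_{J,A}\uhat=0$.
\end{lemma}

\begin{proof}
The supports converge in the Hausdorff sense, so the Arzel\`a--Ascoli argument gives the subsequence and the map $\uhat$. Embed $Q$ in a projective space and choose a linear projection $\varpi$ to $\PP^n$ whose centre misses $|Y|$. For large $\nu$ it restricts to a branched covering $\Gamma_\nu\to\PP^n$. The branch divisors have bounded degree, so we may assume that they converge to a divisor $D$.

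Let $y\in O$ be a smooth point of $|Y|$ with $\varpi(y)\notin|D|$, and choose $y_\nu\in\Gamma_\nu$ converging to $y$. Over a small ball about $\varpi(y)$ the coverings are trivial for large $\nu$. Let $s_\nu$ be the holomorphic section through $y_\nu$. These sections stay away from the centre of $\varpi$. By Montel's theorem they subconverge to a section $s$, which parametrizes $|Y|$ near $y$. By Lemma~\ref{LemRegular} the maps $w_\nu\circ s_\nu$ are bounded in $C^{1,\al}$ near $\varpi(y)$. Hence $\uhat$ is a $C^1$-solution near $y$. On a resolution of $Y_i$ the remaining points form a nowhere dense analytic set, and Lemma~\ref{LemRegular} removes it.
\end{proof}

\begin{lemma}\label{LemHomology}
Let $\Gamma_\nu\to Y$ be as above and let $W$ be a closed manifold. If continuous maps $w_\nu\colon\Gamma_\nu\to W$ converge to $\uhat\colon|Y|\to W$ in the sense of Lemma~\ref{LemLimit}, then $(w_\nu)_*[\Gamma_\nu]=\sum_im_i\uhat_*[Y_i]$ for large $\nu$.
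\end{lemma}

\begin{proof}
Let $\mathcal N$ be a neighbourhood of $|Y|$ that deformation retracts onto it, and extend $\uhat$ to $\mathcal N$ by the retraction. For large $\nu$ we have $\Gamma_\nu\subset\mathcal N$, and $w_\nu$ is uniformly close, hence homotopic, to $\uhat|_{\Gamma_\nu}$. The group $H_{2n}(\mathcal N;\mathbb Z)$ is free on the classes $[Y_i]$. By convergence of currents, the integer coefficients of $[\Gamma_\nu]$ converge to the $m_i$. So they are eventually equal to them.
\end{proof}

\subsection{Proof of Gromov compactness}\label{SubProof}

\begin{proof}[Proof of Theorem~\ref{ThmGromov}]
The proof has four steps.

\step{1} Theorem~\ref{ThmModulo} provides $Z$, $P_\infty$, the meromorphic vortex $(A,u)$, and isomorphisms $\gamma_\nu$ satisfying (Connection). By hypothesis $Z=\emptyset$ or $n=2$. So Theorem~\ref{ThmGlobal} provides $\iota$ and $g_\nu$. The graphs $\Gamma_\nu\subset X\times\PP^N$ of $g_\nu\circ\iota$ all have the same degree. Hence a subsequence converges to a cycle $Y$, which is (Rescaling).

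\step{2} We verify (Domain). The projection $\Gamma_\nu\to X$ has degree one, so the same is true of $Y\to X$. Thus exactly one component $Y_0$ dominates $X$, it has multiplicity one, and it is birational to $X$.

The cycle $Y$ lies in the closure of a $\GL(N+1,\C)$-orbit in the Chow variety. So there are a smooth algebraic curve $\mathcal C$, a point $t_0\in\mathcal C$, and a morphism $g\colon\mathcal C\setminus\{t_0\}\to\GL(N+1,\C)$ such that the graphs of $g(t)\circ\iota$ tend to $Y$ as $t\to t_0$. The closure $\mathcal Y$ of the graph of $(x,t)\mapsto g(t)\iota(x)$ maps birationally to $X\times\mathcal C$, and its fibre over $(x,t_0)$ is $\pi^{-1}(x)$. By Hironaka's theorem, $\mathcal Y$ is dominated by a composition of blow-ups of $X\times\mathcal C$ with smooth centres. The fibres of such a composition are connected by chains of rational curves, and hence so are their images $\pi^{-1}(x)$.

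\step{3} Cover $X\setminus Z$ by countably many relatively compact balls $B$ over which $P_\infty$ is trivial. By Theorem~\ref{ThmGlobal}, Lemma~\ref{LemLimit} applies with $O=B\times\PP^N$ to the sections $\gamma_\nu^*u_\nu$, regarded as maps on $\Gamma_\nu$. By construction, the isomorphisms $\gamma_\nu$ belonging to different compact sets differ by gauge transformations that converge to the identity. So a diagonal argument yields a section $\uhat$ over $|Y|\setminus\pi^{-1}(Z)$ that satisfies (Holomorphicity) and (Map).

\step{4} For general $x\in X\setminus Z$, the fibre $\pi^{-1}(x)$ is a single point $y\in Y_0$. By (Map) and Theorem~\ref{ThmModulo}\,(i) we have $\uhat(y)=\lim\gamma_\nu^*u_\nu(x)=u(x)$. This is (Principal component). If $Z=\emptyset$, then (Homology) is Lemma~\ref{LemHomology} with $W=P_\infty(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmMaps}]
The graph map $(\mathrm{id},u_\nu)\colon X_\nu\to W:=\PP^m\times M$ is pseudoholomorphic, and $\Om_\nu:=\FS+u_\nu^*\om$ is a K\"ahler form on $X_\nu$. Given $x\in X_\nu$, let $w$ be the composition of the graph map with a chart of $W$ centred at the image of $x$. Apply \eqref{EqFirst} and \eqref{EqSecond} with target $W$ and $A=0$. In any holomorphic coordinates on $X_\nu$ they give
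\[
|\del_{\bar v}w|\le C|w|\,|\del_vw|,\qquad|w_{\vv}|\le C|\del_vw|^2,\qquad|\del_vw|^2\le C\,\Om_\nu(v),
\]
with constants depending only on $W$. Let $d_\nu$ be the distance of $W$, restricted to the graph. Lemma~\ref{LemChirka} with $\psi=0$ provides a $C\Om_\nu$-pole $h_x$ at $x$ with $h_x\ge\log d_\nu(x,\cdot)^2-C$.

The integrals $\int\Om_\nu\wedge\FS^{n-1}$ are bounded. By Lemma~\ref{LemBundle} there is a fixed $d\ge n+2$ such that each $\cO_{X_\nu}(d)$ has a metric with curvature at least $(2n+2)C\Om_\nu$. Let $f_\nu$ be the embedding given by an orthonormal basis of $H^0(X_\nu,K_{X_\nu}\otimes\cO(d))$. The $X_\nu$ have bounded degree. So after passing to a subsequence, these spaces have a fixed dimension $N+1$, and the graphs of $f_\nu$ have bounded degree and converge to a cycle $Y$. Its support is connected, being a Hausdorff limit of connected sets. By Proposition~\ref{PropSeparate},
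\[
\dist\bigl(u_\nu(x),u_\nu(y)\bigr)^{2n+1}\le C\dist\bigl(f_\nu(x),f_\nu(y)\bigr).
\]
Now apply Lemma~\ref{LemLimit} with $O=\PP^m\times\PP^N$ and $A_\nu=0$, and then Lemma~\ref{LemHomology}. A $J$-holomorphic map of class $C^1$ is smooth by elliptic regularity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorFinite}]
Suppose that $u_\nu\colon X\to M$ are pairwise non-homotopic $J$-holomorphic maps of bounded energy. Apply Theorem~\ref{ThmGromov} with trivial $G$, and extend $\uhat$ continuously to a semialgebraic neighbourhood $\mathcal N$ of $|Y|$. The set of $g\in\GL(N+1,\C)$ for which the graph of $g\circ\iota$ lies in $\mathcal N$ is semialgebraic, so it has finitely many path components. The homotopy class of $x\mapsto\uhat(x,g\iota(x))$ is constant on each of them. By (Map), for large $\nu$ the map $u_\nu$ is uniformly close, hence homotopic, to $x\mapsto\uhat(x,g_\nu\iota(x))$. This is a contradiction.
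\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS} M. Abouzaid, M. McLean, and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem{Bis} E. Bishop, \emph{Conditions for the analyticity of certain sets}, Michigan Math. J. \textbf{11} (1964), 289--304.

\bibitem{Blo} Z. B\l ocki, \emph{The Bergman metric and the pluricomplex Green function}, Trans. Amer. Math. Soc. \textbf{357} (2005), 2613--2625.

\bibitem{Can} R. Caniato, \emph{Sharp partial regularity of weakly pseudoholomorphic maps into projective algebraic varieties}, arXiv:2611.24815.

\bibitem{CGMS} K. Cieliebak, A. R. Gaio, I. Mundet i Riera, and D. A. Salamon, \emph{The symplectic vortex equations and invariants of Hamiltonian group actions}, J. Symplectic Geom. \textbf{1} (2002), 543--645.

\bibitem{CGS} K. Cieliebak, A. R. Gaio, and D. A. Salamon, \emph{$J$-holomorphic curves, moment maps, and invariants of Hamiltonian group actions}, Internat. Math. Res. Notices (2000), 831--882.

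\bibitem{DW} G. D. Daskalopoulos and R. A. Wentworth, \emph{Convergence properties of the Yang--Mills flow on K\"ahler surfaces}, J. Reine Angew. Math. \textbf{575} (2004), 69--99.

\bibitem{Dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

\bibitem{DemBook} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{34} (2001), 525--556.

\bibitem{DO} K. Diederich and T. Ohsawa, \emph{An estimate for the Bergman distance on pseudoconvex domains}, Ann. of Math. \textbf{141} (1995), 181--190.

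\bibitem{DonKro} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{DS} S. K. Donaldson and S. Sun, \emph{Gromov--Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. \textbf{213} (2014), 63--106.

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{Fuj} A. Fujiki, \emph{Closedness of the Douady spaces of compact K\"ahler spaces}, Publ. Res. Inst. Math. Sci. \textbf{14} (1978), 1--52.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, second ed., Springer, 1983.

\bibitem{Gro} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{Hir} H. Hironaka, \emph{Resolution of singularities of an algebraic variety over a field of characteristic zero I, II}, Ann. of Math. \textbf{79} (1964), 109--326.

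\bibitem{Iva} S. Ivashkovich, \emph{The Hartogs-type extension theorem for meromorphic maps into compact K\"ahler manifolds}, Invent. Math. \textbf{109} (1992), 47--54.

\bibitem{IR} S. Ivashkovich and J.-P. Rosay, \emph{Schwarz-type lemmas for solutions of $\bar\partial$-inequalities and complete hyperbolicity of almost complex manifolds}, Ann. Inst. Fourier \textbf{54} (2004), 2387--2435.

\bibitem{IS} S. Ivashkovich and V. Shevchishin, \emph{Gromov compactness theorem for $J$-complex curves with boundary}, Internat. Math. Res. Notices (2000), 1167--1206; numbering as in arXiv:math/9903047.

\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. \textbf{149} (1999), 785--829.

\bibitem{MunHK} I. Mundet i Riera, \emph{A Hitchin--Kobayashi correspondence for K\"ahler fibrations}, J. Reine Angew. Math. \textbf{528} (2000), 41--80.

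\bibitem{MunGW} I. Mundet i Riera, \emph{Hamiltonian Gromov--Witten invariants}, Topology \textbf{42} (2003), 525--553.

\bibitem{MT} I. Mundet i Riera and G. Tian, \emph{A compactification of the moduli space of twisted holomorphic maps}, Adv. Math. \textbf{222} (2009), 1117--1196.

\bibitem{Nad} A. M. Nadel, \emph{Multiplier ideal sheaves and K\"ahler--Einstein metrics of positive scalar curvature}, Ann. of Math. \textbf{132} (1990), 549--596.

\bibitem{Ott} A. Ott, \emph{Removal of singularities and Gromov compactness for symplectic vortices}, J. Symplectic Geom. \textbf{12} (2014), 257--311; arXiv:0912.2500.

\bibitem{Ric} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. \textbf{175} (1968), 257--286.

\bibitem{RT} T. Rivi\`ere and G. Tian, \emph{The singular set of $J$-holomorphic maps into projective algebraic varieties}, J. Reine Angew. Math. \textbf{570} (2004), 47--87.

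\bibitem{Shi} B. Shiffman, \emph{On the removal of singularities of analytic sets}, Michigan Math. J. \textbf{15} (1968), 111--120.

\bibitem{Siu} Y.-T. Siu, \emph{Extension of meromorphic maps into K\"ahler manifolds}, Ann. of Math. \textbf{102} (1975), 421--462.

\bibitem{Sko} H. Skoda, \emph{Prolongement des courants, positifs, ferm\'es de masse finie}, Invent. Math. \textbf{66} (1982), 361--376.

\bibitem{TY} G. Tian and B. Yang, \emph{Compactification of the moduli spaces of vortices and coupled vortices}, J. Reine Angew. Math. \textbf{553} (2002), 17--41.

\bibitem{Uhl} K. K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. \textbf{83} (1982), 31--42.

\bibitem{UY} K. K. Uhlenbeck and S.-T. Yau, \emph{On the existence of Hermitian--Yang--Mills connections in stable vector bundles}, Comm. Pure Appl. Math. \textbf{39} (1986), S257--S293.

\bibitem{Wan} C. Wang, \emph{Regularity and blow-up analysis for $J$-holomorphic maps}, Commun. Contemp. Math. \textbf{5} (2003), 671--704.

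\bibitem{Weh} K. Wehrheim, \emph{Uhlenbeck compactness}, European Mathematical Society, 2004.

\end{thebibliography}

\end{document}
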